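\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hop}{hop}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\mathrm{i}}

\title{Shortcut Sets and Directed Hopsets Beyond the Cube-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a directed graph on $n$ vertices, the \emph{shortcut set} problem asks how small the diameter can be made by adding $O(n)$ edges of the transitive closure. A \emph{hopset} must in addition preserve distances along paths with few edges.

Kogan and Parter [SODA'22] improved the folklore diameter $\tilde O(\sqrt n)$ to $\tilde O(n^{1/3})$, and Bernstein and Wein [SODA'23] matched this for $(1+\epsilon)$-approximate hopsets. The exponent $1/3$ has not been improved since. The best lower bound is $\Omega(n^{1/4})$.

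We construct shortcut sets with $O(n)$ edges and diameter $O(n^{1-1/\sqrt2+\delta})$ for every $\delta>0$, and in particular with diameter $O(n^{0.293})$. With the same number of edges, we obtain $(1+\epsilon)$-approximate hopsets with hopbound $O(n^{0.326})$ in weighted digraphs, and \emph{exact} hopsets with hopbound $O(n^{0.44})$ in unweighted digraphs, where only the folklore bound was known. The proofs count detours around shortest paths by means of a new trace inequality for fractional powers of triangular matrices.
\end{abstract}

\section{Introduction}

The cost of many reachability and shortest path algorithms is governed by the number of edges, or \emph{hops}, on the paths they must discover. This is true in the dynamic, parallel, distributed and streaming settings. A standard remedy is to add a few edges so that every path can be replaced by one with at most $h$ hops. The added edges are called a \emph{shortcut set} of diameter $h$ if only reachability matters, and a \emph{hopset} with hopbound $h$ if distances must be preserved too. Thorup \cite{Tho92} asked how far a linear number of edges can reduce the diameter.

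Kyng, Meierhans and Probst Gutenberg \cite{KMP22} called the absence of sparse directed hopsets with $h\ll\sqrt n$ the \emph{directed hopset barrier}. They bypassed it for incremental single-source shortest paths (SSSP), and raised the possibilities that decremental algorithms can bypass it too and that hopsets themselves can be improved. Partially dynamic approximate SSSP is now solved in almost-linear time \cite{Liu25,CLMW26}. The extremal question behind the barrier is still open, and it is the subject of this article.

\subsection{Prior Work}

Unless stated otherwise, the bounds below are for sets of $O(n)$ edges and for polynomially bounded integer weights.

\paragraph{Lower Bounds.} Hesse \cite{Hes03} showed that a polynomial diameter can be unavoidable. The best bound is $\Omega(n^{1/4})$. It is due to Bodwin and Hoppenworth \cite{BH23}, with logarithmic factors removed in \cite{VXX24}. Exact hopsets need hopbound $\tilde\Omega(\sqrt n)$ in weighted graphs \cite{BH23} and $\Omega(n^{2/7})$ in unweighted graphs \cite{HXX25}.

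\paragraph{Beyond the Square Root.} Joining all pairs among $\sqrt n$ random vertices gives an exact hopset with hopbound $\tilde O(\sqrt n)$ \cite{UY91}. For exact hopsets we know of no better bound, even in unweighted undirected graphs. Kogan and Parter \cite{KP22} connected random vertices to random paths, and obtained shortcut sets of diameter $h$ and size $\tilde O(n^2/h^3+(n/h)^{3/2})$. At linear size this is $h=\tilde O(n^{1/3})$. Bernstein and Wein \cite{BW23} reached the same exponent for $(1+\epsilon)$-approximate hopsets. Later work has concentrated on efficient constructions \cite{HRZ26,BDH+26}, and $n^{1/3}$ remains the best upper bound; see \cite{BFH+26}.

\paragraph{Bridges.} The structural work closest to ours is by Bodwin, Hoppenworth and Trabelsi \cite{BHT23}. They study path systems without \emph{bridges}, that is, without detours around one path that are assembled from other paths. We borrow this term. Their bounds imply that $n$ such paths in an $n$-vertex directed acyclic graph (DAG) have average length $O(n^{5/16})$. This does not give shortcut sets. Two paths in their setting share at most one vertex, whereas the paths in \cite{BH23} overlap at every scale. Moreover, a bridge need not save any hops.

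\subsection{Our Contribution}

In the following theorems, $\delta>0$ is an arbitrary constant. All sets can be computed in expected polynomial time. Our main result concerns shortcut sets.

\begin{theorem}\label{thm:short}
Every $n$-vertex digraph has a shortcut set with $O(n)$ edges and diameter $O(n^{1-1/\sqrt2+\delta})$. More generally, for $1\le h\le n$ it has a shortcut set of diameter $O(h)$ and size
\[
O\Big(n^{\delta}\big(n^2/h^{2+\sqrt2}+(n/h)^{\sqrt2}\big)\Big).
\]
\end{theorem}

Here $1-1/\sqrt2<0.293$. Both terms of the trade-off improve on those of \cite{KP22}. The same construction beats folklore sampling for exact distances.

\begin{theorem}\label{thm:exact}
Every $n$-vertex directed or undirected graph with integer weights in $[1,W]$ has an exact hopset with $O(n)$ edges and hopbound $O\big((n^{3/2}W)^{1-1/\sqrt2}\,n^\delta\big)$. For unweighted graphs this gives $O(n^{0.44})$.
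\end{theorem}

Thus the $\tilde\Omega(\sqrt n)$ lower bound of \cite{BH23} requires polynomially large weights. For such weights we obtain approximate hopsets below the cube root.

\begin{theorem}\label{thm:apx}
Let $\epsilon\ge1/\mathrm{polylog}(n)$. Every $n$-vertex digraph with integer weights in $[1,\mathrm{poly}(n)]$ has a $(1+\epsilon)$-approximate hopset with $O(n)$ edges and hopbound $O(n^{\gamma_\star+\delta})$, where $\gamma_\star=\frac{1+\sqrt2}{6+\sqrt2}<0.326$.
\end{theorem}

\paragraph{What Remains Open.} Theorem~\ref{thm:short} closes almost half of the gap between the exponents $1/3$ and $1/4$, but we do not determine the true exponent. Our constructions do not run in near-linear time, so they do not by themselves speed up dynamic or parallel algorithms.

\section{Preliminaries}

\paragraph{Graphs.} Let $G=(V,E)$ have $n$ vertices, nonnegative weights $w$ and distances $d$. An edge $(u,v)$ may be added only if $d(u,v)<\infty$, and it receives weight $d(u,v)$. A set $H$ of such edges is a $(1+\epsilon)$-approximate hopset with hopbound $h$ if every reachable pair $(s,t)$ is joined in $G\cup H$ by a path with at most $h$ hops and weight at most $(1+\epsilon)d(s,t)$. It is exact if $\epsilon=0$. A shortcut set is the special case in which all weights are zero.

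The \emph{skip edges of stride $s$} of a path $v_0,\dots,v_{D-1}$ are the edges $(v_a,v_{a+s})$ with $a$ divisible by $s$. There are at most $D/s$ of them. They replace any subpath of $\ell$ hops by a path with at most $2s+\ell/s$ hops and no larger weight. We also use the following standard reduction.

\begin{lemma}\label{lem:sub}
Let $1\le n'\le n$. There are $\ell=O((n/n')\log n)$ and a set $V'$ of at most $n'$ vertices such that every reachable pair has a shortest path on which any $\ell$ consecutive vertices meet $V'$. Let $G'$ be the graph on $V'$ that has an edge of weight $d(u,v)$ whenever some shortest $u$-$v$ path has at most $\ell$ hops. Then a hopset of $G'$ with hopbound $h$ is a hopset of $G$ with hopbound $(h+2)\ell$ and the same approximation.
\end{lemma}
\begin{proof}
Fix one shortest path per pair and choose $V'$ at random. A union bound over the at most $n^3$ subpaths with $\ell$ vertices gives the first claim. It follows that $G'$ preserves the distances within $V'$. Each edge of $G'$, and each of the two ends of a fixed path, costs at most $\ell$ hops in $G$.
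\end{proof}

\begin{theorem}[DAG projections, {\cite[Theorem 1.1 and Section 1.3]{HJS26}}]\label{thm:proj}
Let $G$ and $\epsilon$ be as in Theorem~\ref{thm:apx}. In randomized polynomial time one can compute a DAG that consists of $n^{o(1)}$ copies of each vertex and of copies of edges of $G$, such that for all $s,t\in V$ some copy of $s$ has distance at most $(1+\epsilon)d(s,t)$ to some copy of $t$.
\end{theorem}

\paragraph{Matrices.} Matrices are complex and of size $N\times N$. We write $\Re X=(X+X^*)/2$, and $\preceq$ is the positive semidefinite order. The Schatten norm $\|X\|_q$ is the $\ell_q$ norm of the singular values, and $\|X\|$ is the operator norm. A function of a nilpotent matrix is defined by its Taylor series at $0$. Complex powers use the principal branch. Throughout, we fix a constant $\alpha$ with
\[
3<\alpha<\alpha_\star:=2+\sqrt2 .
\]
Note that $1/\alpha_\star=1-1/\sqrt2$. We rely on three known results.

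\begin{theorem}[Hein\"avaara \cite{Hei23}]\label{thm:hei}
For Hermitian $A,B$ there is a positive measure $\mu$ on $\mathbb R^2\setminus\{0\}$ with the following property. If $\phi$ is measurable, $\phi(0)=0$, and $\phi(t)/t$ is locally integrable on $\mathbb R$, then for all real $x,y$
\[
\int\phi(xa+yb)\,d\mu(a,b)=\int_0^1\tr\phi\big(t(xA+yB)\big)\,\frac{1-t}{t}\,dt .
\]
\end{theorem}

\begin{theorem}[Macaev, see {\cite[Chapter III]{GK70}}]\label{thm:mac}
Every strictly upper triangular $X$ satisfies $\|X\|_\alpha\le C\|\Re X\|_\alpha$, where $C$ depends only on $\alpha$.
\end{theorem}

\begin{theorem}[Matrix Chernoff bound \cite{Tro12}]\label{thm:chernoff}
Let $X$ be the average of $m$ independent positive semidefinite matrices, each with mean $I$ and norm at most $R$. Then $\Pr[\|X-I\|>t]\le2Ne^{-t^2m/(3R)}$ for $0<t\le1$.
\end{theorem}

\begin{lemma}\label{lem:trunc}
Let $Z$ be Hermitian and $\tau>0$.
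\begin{enumerate}
\item[(a)] If $M\preceq Z+\tau I$, then the $\alpha$-th powers of the eigenvalues of $M$ above $2\tau$ sum to at most $2^\alpha\|Z\|_\alpha^\alpha$.
\item[(b)] If $X$ is strictly upper triangular and $\pm2\Re X\preceq Z+\tau I$, then $\|X\|_\alpha^\alpha=O(\|Z\|_\alpha^\alpha+\tau^{\alpha-2}\|X\|_2^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the $l$-th eigenvalue of $M$ exceeds $2\tau$, then by Weyl's monotonicity it is at most twice the $l$-th eigenvalue of $Z$. This gives (a). For (b), apply (a) to $\pm2\Re X$. Each remaining eigenvalue $\nu$ satisfies $|\nu|^\alpha\le(2\tau)^{\alpha-2}\nu^2$. Now use Theorem~\ref{thm:mac}.
\end{proof}

\section{Overview}

\paragraph{The Cube Root as a Third Moment.} Consider an idealized hard instance: a DAG with $n$ designated paths of $D$ vertices each, in which every vertex lies on $D$ of these paths. Suppose that each is the only path between its endpoints, and that any two share at most one vertex. Let $T_{uv}=1$ if $u$ precedes $v$ on a designated path, and $T_{uv}=0$ otherwise. This matrix has three properties.
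\begin{enumerate}
\item It is strictly upper triangular in a topological order.
\item $T+T^*+DI$ is a Gram matrix, hence positive semidefinite. It has the eigenvalue $D^2$.
\item $\tr(T^qT^*)\le nD^{q+1}$, because a walk between two vertices of a designated path cannot leave it.
\end{enumerate}
Since $\tr(T+T^*)^3=6\tr(T^2T^*)$, we get $D^6=O(nD^3)$, that is, $D=O(n^{1/3})$.

\paragraph{Fractional Moments.} The same argument for $q=3$ would give $D=O(n^{1/4})$. However, for $T=A+\im B$ with $A,B$ Hermitian we have $\Re\tr(T^3T^*)=\tr A^4-\tr B^4$, which does not control any norm. We therefore take $q=\alpha-1$ between $2$ and $3$. Theorem~\ref{thm:hei} replaces $T$ by a measure on complex numbers $z=|z|e^{\im\theta}$, and the trace becomes essentially the integral of $|z|^\alpha\cos((\alpha-2)\theta)$. The second property confines large $z$ to about $|\theta|\le\pi/2$. The integrand is still negative near the imaginary axis, but the first property limits how much mass can lie there. The positive part dominates as long as $\alpha<2+\sqrt2$.

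\paragraph{From Detours to Shortcuts.} In a real instance the paths overlap, and a detour helps only if it has few hops. We therefore build $T$ from random samples, one for each scale. For the scale of $g$ hops we sample a $g/D$ fraction of the paths and give them skip edges of stride somewhat below $g$. Each scale then costs about the same number of edges, and every sampled subpath can be traversed quickly. We also multiply the entry of an $\ell$-hop subpath by $\zeta^\ell$ for a complex variable $\zeta$. The Schwarz lemma then shows that long detours contribute almost nothing to the trace. Since the trace is large, short detours exist.

\paragraph{Weights.} For exact distances we record the elapsed weight in each vertex, which forces every detour to have the correct weight. For large weights this is too expensive, and detours may be too heavy to be taken often. Still, a path can afford \emph{one} local detour, and the detours sweep out many vertices. This lets us run the vertex-to-path sampling of \cite{KP22,BW23} with fewer sampled vertices.

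\section{A Trace Inequality}

For $\Lambda>0$ and $\Re z>-2\Lambda$ we define
\[
f(z)=z^3(z+2\Lambda)^{\alpha-4},\qquad F(z)=\int_0^1(1-t)f(tz)\,dt .
\]
In this section, constants depend only on $\alpha$.

\begin{theorem}\label{thm:trace}
There are $c,C>0$ such that every strictly upper triangular $T$ with $\Re T\succeq-\Lambda I$ satisfies
\begin{align}
\|F(T)\|_{\alpha/(\alpha-1)}&\le C\|T\|_\alpha^{\alpha-1},\label{eq:upper}\\
\Re\tr\big(F(T)T^*\big)&\ge c\|T\|_\alpha^\alpha-C\Lambda^{\alpha-2}\|T\|_2^2.\label{eq:lower}
\end{align}
\end{theorem}

The proof compares the integrand with a homogeneous subharmonic function. This device is classical for conjugate functions \cite{Pic72}; see \cite{Lon26} for recent sharp forms of Macaev's theorem that use such comparison functions.

Write $T=A+\im B$ with $A,B$ Hermitian. Let $\mu$ be the measure of Theorem~\ref{thm:hei}, viewed as a measure in the variable $z=a+\im b$.

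\begin{lemma}\label{lem:moments}
The support of $\mu$ is bounded and lies in $\{\Re z\ge-\Lambda\}$. We have $\int z^q\,d\mu=0$ for all integers $q\ge1$, and
\[
\int|z|^\alpha d\mu=\Omega(\|T\|_\alpha^\alpha),\qquad
\int|z|^2d\mu=\tfrac16\|T\|_2^2,\qquad
\int f(z)\bar z\,d\mu=\tr\big(F(T)T^*\big).
\]
\end{lemma}
\begin{proof}
The claims on the support follow by taking for $\phi$ the indicator of $(-\infty,-\Lambda)$, or of $\{|t|>R\}$ for large $R$. Taking $\phi(t)=|t|^q$ with $q>0$ gives $\int|a|^qd\mu=\tr|A|^q/(q(q+1))$, and likewise for $b$ and $B$. This proves the first two displayed claims and shows that all moments are finite.

For $\phi(t)=t^q$, both sides of the identity in Theorem~\ref{thm:hei} are polynomials in $x,y$. Hence for every complex $u$,
\[
\int(z+u\bar z)^q\,d\mu=\frac{\tr(T+uT^*)^q}{q(q+1)} .
\]
Setting $u=0$ gives $\int z^qd\mu=0$. The coefficient of $u$ for the exponent $q+1$ gives
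\[
\int z^q\bar z\,d\mu=\frac{\tr(T^qT^*)}{(q+1)(q+2)}=\int_0^1(1-t)\tr\big((tT)^qT^*\big)\,dt .
\]
So the last claim holds with $f$ replaced by any polynomial that vanishes at $0$. The Taylor polynomials of $f(z)/z$ around a large positive number converge uniformly on a disk whose interior contains $0$ and the support of $\mu$. We can pass to the limit, since $\int|z|^2d\mu$ is finite and $F(T)$ involves only finitely many Taylor coefficients at $0$.
\end{proof}

\begin{lemma}\label{lem:jensen}
With $\theta=|\arg z|\in[0,\pi]$, we have
\[
\int|z|^\alpha\cos(\alpha\theta)\,d\mu\le0\qquad\text{and}\qquad\int|z|^\alpha\cos(\alpha(\pi-\theta))\,d\mu\le0 .
\]
\end{lemma}
\begin{proof}
Let $\tau\ne0$ and $y$ be real. Theorem~\ref{thm:hei} with $\phi(t)=\log|1-t|$ gives
\[
\int\log\Big|1-\frac{a+yb}\tau\Big|\,d\mu=\int_0^1\log\Big|\det\Big(I-\frac{t(A+yB)}\tau\Big)\Big|\,\frac{1-t}t\,dt .
\]
We average over $y$ with density $1/(\pi(1+y^2))$. Fubini's theorem applies on both sides. Indeed, $\int_0^1|\phi(tx)|\,dt/t=O(|x|^{1/2})$, so by Theorem~\ref{thm:hei} for $|\phi|$ the absolute integrals grow at most like $(1+|y|)^{1/2}$.

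For a nonzero polynomial $R$, the average of $\log|R(y)|$ is at least $\log|R(\im)|$, with equality if all roots are real. (This is the Poisson formula applied to each linear factor.) Since $\det(I-tT/\tau)=1$, we obtain
\begin{equation}\label{eq:jensen}
\int\log|1-z/\tau|\,d\mu\ge0 .
\end{equation}
Next we use the classical identity
\[
\int_0^\infty\Big(\log\Big|1-\frac z\tau\Big|+\Re\sum_{q=1}^3\frac{z^q}{q\tau^q}\Big)\alpha\tau^{\alpha-1}d\tau=\frac{\pi}{\sin\pi\alpha}\,|z|^\alpha\cos(\alpha(\pi-\theta)).
\]
To verify it for $z\notin[0,\infty)$, integrate by parts. The left side becomes the real part of
\[
-z^4\int_0^\infty\frac{\tau^{\alpha-4}}{\tau-z}\,d\tau=\frac{\pi(-z)^\alpha}{\sin\pi\alpha}.
\]
The case $z>0$ follows by continuity. As $3<\alpha<4$, the absolute value of the integrand has integral $O(|z|^\alpha)$. So we may integrate the identity against $\mu$ and exchange the integrals. The left side is then nonnegative by \eqref{eq:jensen} and Lemma~\ref{lem:moments}. Since $\sin\pi\alpha<0$, the second claim follows. Replacing $z$ by $-z$ gives the first.
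\end{proof}

The next lemma is the source of the threshold $2+\sqrt2$.

\begin{lemma}\label{lem:angle}
Let $\beta=\alpha-2$. There are $c>0$ and $x,y\le0$ such that $\chi(\theta)=x\cos(\alpha\theta)+y\cos(\alpha(\pi-\theta))$ satisfies $\cos(\beta\theta)\ge c+\chi(\theta)$ on $[0,\pi/2]$.
\end{lemma}
\begin{proof}
Let $\theta_0=\pi/2-\pi/\alpha$, so that $\alpha\theta_0=\beta\pi/2\in(\pi/2,\pi)$. From $\alpha<2+\sqrt2$ we get $(\alpha-2)(\alpha-1)<\alpha$, which says that
\begin{equation}\label{eq:angle}
\beta\theta_0+\beta\pi/2<\pi .
\end{equation}
In particular $\beta\theta_0<\pi/2$ and $\cos(\beta\theta_0)+\cos(\beta\pi/2)>0$. For a sufficiently small $c>0$, let $\chi(\theta)=R\cos(\alpha(\theta-\theta_0)+\varphi)$ with $R>0$ have the same value and derivative as $\cos(\beta\theta)-c$ at $\theta_0$. For $c=0$ we would have $\tan\varphi=(\beta/\alpha)\tan(\beta\theta_0)$, so we can take $0<\varphi<\beta\theta_0$.

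Since $\sin\pi\alpha\ne0$, we can write $\chi$ in the stated form. Its coefficients satisfy
\begin{align*}
y\sin\pi\alpha&=\chi'(0)/\alpha=R\sin(\beta\pi/2-\varphi)>0,\\
x\sin\pi\alpha&=-\chi'(\pi)/\alpha=R\sin(\beta\pi/2+\varphi)>0,
\end{align*}
where the last inequality uses \eqref{eq:angle}. Thus $x,y<0$.

Let $e(\theta)=\cos(\beta\theta)-c-\chi(\theta)$. Then $e(\theta_0)=e'(\theta_0)=0$. The function
\[
q(\theta):=e''(\theta)+\alpha^2e(\theta)=(\alpha^2-\beta^2)\cos(\beta\theta)-\alpha^2c
\]
is decreasing on $[0,\pi/2]$ and positive at $\theta_0$. For $0\le\theta\le\theta_0$ this gives
\[
e(\theta)=\frac1\alpha\int_\theta^{\theta_0}\sin(\alpha(t-\theta))\,q(t)\,dt\ge0 .
\]
On $(\theta_0,\pi/2)$, let $s(\theta)=\sin(\alpha(\theta-\theta_0))>0$ and $\omega=e's-es'$. As $\omega'=qs$, the function $\omega$ first increases and then decreases. Its boundary values are $\omega(\theta_0)=0$ and
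\[
\omega(\pi/2)=\alpha e(\pi/2)=\alpha\big(\cos(\beta\pi/2)+\cos(\beta\theta_0)-2c\big)\ge0 .
\]
So $\omega\ge0$ throughout. Hence $e/s$ is nondecreasing. It tends to $0$ at $\theta_0$, and therefore $e\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Take $c$ and $\chi$ from Lemma~\ref{lem:angle}. We claim that for $\Re z\ge-\Lambda$ and $\theta=|\arg z|$,
\[
\Re\big(f(z)\bar z\big)\ge\big(c/2+\chi(\theta)\big)|z|^\alpha-C\Lambda^{\alpha-2}|z|^2 .
\]
Let $\kappa$ be a large constant. If $|z|\ge\kappa\Lambda$, then $\theta\le\pi/2+O(1/\kappa)$ and the left side is $|z|^\alpha(\cos(\beta\theta)+O(1/\kappa))$. The claim then follows from Lemma~\ref{lem:angle} by continuity. If $|z|\le\kappa\Lambda$, then both $|z|^\alpha$ and $|f(z)\bar z|\le\Lambda^{\alpha-4}|z|^4$ are $O(\Lambda^{\alpha-2}|z|^2)$, so the claim holds for large $C$. We integrate it against $\mu$. The term with $\chi$ has nonnegative integral by Lemma~\ref{lem:jensen}, and Lemma~\ref{lem:moments} yields \eqref{eq:lower}.

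For \eqref{eq:upper} it suffices to bound $f(T)$, because $tT$ also satisfies the hypothesis for $t\in[0,1]$. With $s=\alpha-3\in(0,1)$ we have $f(T)=T^2X$, where
\[
X=T(T+2\Lambda I)^{s-1}=\frac{\sin\pi s}\pi\int_0^\infty\tau^{s-1}R_\tau T\,d\tau,\qquad R_\tau=(T+(2\Lambda+\tau)I)^{-1}.
\]
The hypothesis gives $\|R_\tau\|\le1/(\Lambda+\tau)$. Also $R_\tau T=I-(2\Lambda+\tau)R_\tau$. So every unit vector $v$ satisfies $\|R_\tau Tv\|\le\min(3,\|Tv\|/\tau)$, and integrating gives $\|Xv\|=O(\|Tv\|^s)$. By the min-max principle for singular values, $\|X\|_{\alpha/s}=O(\|T\|_\alpha^s)$. H\"older's inequality completes the proof.
\end{proof}

\section{A Bridging Lemma}

We now turn the trace inequality into a combinatorial statement. It concerns increasing sequences in $[N]$ and does not refer to a graph.

\subsection{Statement}

Fix constants $J\in\mathbb N$ and $c_0>0$. From now on, hidden constants may depend on $\alpha$, $J$ and $c_0$, and $k$ is an integer that is sufficiently large in terms of these. We put $g_i=k^i$ and $D=k^J$.

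\begin{definition}
A \emph{line} is an increasing sequence $(v_a)_{a\in S}$ of \emph{points} in $[N]$, indexed by a set of \emph{positions} $S\subseteq\{0,\dots,D-1\}$. A \emph{segment of level $i$} is a nonempty restriction of a line to an interval of positions $[tg_i,(t+1)g_i)$, where $t$ is an integer. For $a<b$, the pair $(v_a,v_b)$ has \emph{length} $b-a$. It is \emph{owned} by the segment of least level that contains it, and it inherits that level. A \emph{bundle} is a set of at most $L$ lines, no two of which have a common point.
\end{definition}

Let $N=nL$, let $\mathcal P$ be a distribution on bundles, and let $p$ be a parameter. We set $\lambda=k^7\max(1,n/p)$ and call a level $i\le J$ \emph{high} if $g_i>\lambda$. In particular, high levels are at least $8$.

\begin{definition}
A \emph{$p$-sample} draws, for each high level $i$, $m_i=\lceil pg_i/D\rceil$ bundles from $\mathcal P$, all independently. The level-$i$ pairs of these $m_i$ bundles are the \emph{arcs of level $i$}.

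A \emph{bridge} for a segment of high level $j$ is a walk of arcs from $u$ to $v$, for some pair $(u,v)$ owned by the segment, that has total length at most $kg_j$ and contains an arc of level $j$. The segment is \emph{weak} if a $p$-sample contains a bridge for it with probability at least $1/k$.
\end{definition}

\begin{lemma}[Bridging Lemma]\label{lem:bridge}
Suppose that $D\le n$, $1\le p\le n^2$, $k\ge\log^2N$ and
\begin{equation}\label{eq:hyp}
D^\alpha\ge k^{32}\cdot\frac{Ln^2}p\cdot\max(1,n/p)^{\alpha-2}.
\end{equation}
Then the expected number of points of a random bundle that lie in no weak segment of their line is less than $c_0LD$.
\end{lemma}

For high $i$ we have $pg_i/D>p\lambda/D\ge k^7n/D\ge k^7$. In particular $m_i\le2pg_i/D$.

\subsection{Proof}

\paragraph{Setup.} Delete from every line the points in its weak segments. This only removes arcs and owned pairs, so the resulting distribution has no weak segments. We may therefore assume that $\mathcal P$ has no weak segments and at least $c_0LD$ points in expectation, and we derive a contradiction.

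Define $\Phi$ by $\Phi^\alpha=\lambda^{\alpha-2}Ln^2/p$. Since $n^2/p\ge\max(1,n/p)^2$ and $\alpha<4$, assumption \eqref{eq:hyp} gives
\begin{equation}\label{eq:small}
\lambda\le D/k\qquad\text{and}\qquad\Phi\le D/k .
\end{equation}
Let $i_0<J$ be the largest level that is not high.

\paragraph{The matrices.} Let $\rho_v$ be $D/n$ plus the probability that $v$ is a point of a random bundle. Then $\sum_v\rho_v\le2LD$. Consider a segment $\sigma$ of level $i$ and a complex number $\zeta$ with $|\zeta|\le1$. Let $K_\sigma(\zeta)$ be the Hermitian matrix supported on the points of $\sigma$ with entries
\[
K_\sigma(\zeta)_{v_av_b}=\frac{\zeta^{b-a}}{\sqrt{\rho_{v_a}\rho_{v_b}}}\qquad(a\le b).
\]
For $|\zeta|=1$ it equals $xx^*$, where $x_{v_a}=\zeta^{-a}/\sqrt{\rho_{v_a}}$. Thus $0\preceq K_\sigma\preceq g_i\diag K_\sigma$. The entries are harmonic in $\zeta$, so by averaging over the circle the same holds for $|\zeta|<1$. We usually omit $\zeta$.

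Let $U_\sigma$ be the strictly upper triangular matrix that retains only the entries of the pairs owned by $\sigma$. Let $K'_\sigma$ be the sum of $K_{\sigma'}$ over the segments $\sigma'\subseteq\sigma$ of level $i-1$. Then $2\Re U_\sigma=K_\sigma-K'_\sigma$.

Sum $U_\sigma$, $K_\sigma$ and $K'_\sigma$ over the level-$i$ segments of one bundle. These segments are disjoint, so the last two sums have norm at most $g_in/D$. We denote the expectations of the three sums by $U_i$, $K_i$ and $K_{i-1}$. We denote their averages over the $m_i$ bundles sampled for level $i$ by $\hat U_i$, $\hat K_i$ and $\hat K'_i$. The choice of $\rho$ ensures $K_i\preceq g_iI$. Hence $K_{i_0}\preceq\lambda I$, and telescoping gives
\begin{equation}\label{eq:telescope}
0\preceq K_i\preceq\lambda I+2\Re\sum_{i_0<l\le i}U_l\qquad(i\ge i_0).
\end{equation}

\begin{lemma}\label{lem:hs}
For high $i$ and $|\zeta|\le1$ we have $\|U_i\|_2^2\le Ln^2/p$ and $\E\|\hat U_i\|_2^2\le2Ln^2/p$. The first bound remains true if some segments are omitted from $U_i$.
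\end{lemma}
\begin{proof}
Let $q_{uv}$ be the probability that $(u,v)$ is a level-$i$ pair of a random bundle. Then $\sum q_{uv}\le LDg_i$. A level-$i$ arc $(u,v)$ is by itself a bridge for any level-$i$ segment that owns $(u,v)$. As no segment is weak, $1-(1-q_{uv})^{m_i}<1/k$, and so $q_{uv}\le1/m_i$.

One bundle contributes at most $n/D$ to an entry in absolute value. Thus $|(U_i)_{uv}|^2\le(n/D)^2q_{uv}^2$, also after omitting segments, and $\E|(\hat U_i)_{uv}|^2\le(n/D)^2(q_{uv}^2+q_{uv}/m_i)$. The claims follow from $(n/D)^2LDg_i/m_i\le Ln^2/p$.
\end{proof}

\paragraph{A dominant level.} For high $i$, let $\Psi_i=\max_{|\zeta|\le1}\|U_i(\zeta)\|_\alpha$. Let $\xi=k^{-1/(2J)}$.

\begin{lemma}\label{lem:level}
There is a high level $j$ such that $\Psi:=\Psi_j=\Omega(D/\sqrt k)$ and $\Psi_i\le\xi\Psi$ for $i_0<i<j$. Moreover, some $\zeta_0$ with $|\zeta_0|=1-1/g_j$ satisfies $\|U_j(\zeta_0)\|_\alpha\ge\Psi/4$.
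\end{lemma}
\begin{proof}
Let $y_v=\sqrt{\rho_v}$. Then $y^*K_J(1)y$ is the expected sum of the squared sizes of the lines in a bundle. By Cauchy--Schwarz this is at least $c_0^2LD^2$. Since $\|y\|^2\le2LD$, we get $\|K_J(1)\|\ge c_0^2D/2$. By \eqref{eq:small} and \eqref{eq:telescope}, $\max_i\Psi_i=\Omega(D)$. A high level $j$ that maximizes $\xi^j\Psi_j$ therefore satisfies the first claim.

By the maximum principle, $\Psi$ is attained on the unit circle. Let $r=1-1/g_j$. The polynomial $U_j$ has degree less than $g_j$, so the maximum principle also applies to $\zeta^{-g_j}U_j(\zeta)$ on $|\zeta|\ge r$. It gives $\Psi\le r^{-g_j}\max_{|\zeta|=r}\|U_j(\zeta)\|_\alpha$, and $r^{-g_j}\le4$.
\end{proof}

The choices of $j$ and $\zeta_0$ do not depend on the sample. By \eqref{eq:small} we have $\Phi=O(\xi\Psi)$.

\paragraph{The sampled matrix.} We next show that the sample approximates $\mathcal P$ spectrally.

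\begin{lemma}\label{lem:conc}
With probability at least $9/10$, all high $i$ and all $|\zeta|\le1$ satisfy
\begin{equation}\label{eq:conc}
\pm(\hat K_i-K_i)\preceq\tfrac1k(K_i+\lambda I),\qquad\pm(\hat K'_i-K_{i-1})\preceq\tfrac1k(K_{i-1}+\lambda I).
\end{equation}
\end{lemma}
\begin{proof}
The two claims have the same proof, so consider the first. Fix $\zeta$. Add $\lambda I$ to the contribution of each sampled bundle, and multiply by $(K_i+\lambda I)^{-1/2}$ on both sides. The resulting matrices have mean $I$ and norm at most $R=1+g_in/(D\lambda)$. From $m_i\ge k^7$ and $p\lambda\ge k^7n$ we get $m_i/R\ge k^7/2$. By Theorem~\ref{thm:chernoff}, the claim holds at $\zeta$ with $1/(2k)$ in place of $1/k$, except with probability $2Ne^{-k^5/24}$. The matrices in \eqref{eq:conc} are $O(N^2)$-Lipschitz in $\zeta$. So a union bound over all levels and an $N^{-4}$-net of the disk proves the lemma.
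\end{proof}

We define
\[
T=\sum_{i_0<i\le j}2^{j-i}\hat U_i,\qquad T'=T-\hat U_j,\qquad\Lambda=2^J\lambda .
\]
If \eqref{eq:conc} holds, then $2\Re\hat U_i\succeq(1-\frac1k)K_i-(1+\frac1k)K_{i-1}-\lambda I$. When we sum these inequalities with the weights $2^{j-i}$, every $K_i$ with $i>i_0$ receives a nonnegative coefficient. Together with $K_{i_0}\preceq\lambda I$, this shows
\begin{equation}\label{eq:accretive}
\Re T(\zeta)\succeq-\Lambda I\quad\text{and}\quad\Re T'(\zeta)\succeq-\Lambda I\qquad\text{for all }|\zeta|\le1 .
\end{equation}

\paragraph{The segments without a bridge.} Given the sample, define $Y$ like $U_j(\zeta_0)$, but omit every segment for which the sample contains a bridge.

\begin{lemma}\label{lem:close}
There is a sample that satisfies \eqref{eq:accretive} and for which, at $\zeta=\zeta_0$, the norms $\|T-U_j\|_\alpha$, $\|Y-U_j\|_\alpha$ and $\|T'\|_\alpha$ are $O(\xi\Psi)$, and $\Lambda^{\alpha-2}\|T\|_2^2=O(\Phi^\alpha)$.
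\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:hs} and~\ref{lem:conc} and Markov's inequality, with probability at least $8/10$ we have both \eqref{eq:conc} and $\|\hat U_i(\zeta_0)\|_2^2=O(Ln^2/p)$ for all high $i$. This gives \eqref{eq:accretive} and the last claim. For $i_0<i\le j$, inequalities \eqref{eq:telescope} and \eqref{eq:conc} give
\[
\pm2\Re(\hat U_i-U_i)\preceq\tfrac1k(K_i+K_{i-1}+2\lambda I)\preceq Z+\lambda I
\]
for a Hermitian $Z$ with $\|Z\|_\alpha=O(\Psi/k)$. By Lemma~\ref{lem:trunc}(b), $\|\hat U_i-U_i\|_\alpha=O(\Psi/k+\Phi)=O(\xi\Psi)$. With Lemma~\ref{lem:level}, this bounds $T'$ and $T-U_j$.

It remains to bound $Y-U_j$. Let $M$ be the expected sum of $K_\sigma+K'_\sigma$ over the omitted level-$j$ segments of a random bundle, and let $\bar M=K_j+K_{j-1}$. Then $\pm2\Re(Y-U_j)\preceq M$ and $0\preceq M\preceq\bar M$. As no segment is weak, averaging over the sample gives $\E M\preceq\bar M/k$.

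The function $\phi(t)=(t-4\lambda)_+^{\alpha-1}$ is convex and nondecreasing. So a unit eigenvector $y$ of $M$ with eigenvalue $\nu$ satisfies $\phi(\nu)\le\phi(y^*\bar My)\le y^*\phi(\bar M)y$. Multiplying by $\nu$ and summing over an eigenbasis, we obtain
\[
\E\tr(M-4\lambda I)_+^\alpha\le\E\tr\big(M\phi(\bar M)\big)\le\tfrac1k\tr\big(\bar M\phi(\bar M)\big)=O(\Psi^\alpha/k).
\]
The last step uses \eqref{eq:telescope} and Lemma~\ref{lem:trunc}(a) with $\tau=2\lambda$. Hence $Z'=(M-4\lambda I)_+$ satisfies $\|Z'\|_\alpha=O(k^{-1/\alpha}\Psi)$ with probability at least $9/10$. Since $M\preceq Z'+4\lambda I$, Lemmas~\ref{lem:trunc}(b) and~\ref{lem:hs} give $\|Y-U_j\|_\alpha=O(k^{-1/\alpha}\Psi+\Phi)=O(\xi\Psi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bridge}]
Fix the sample from Lemma~\ref{lem:close}, and let $X(\zeta)=F(T(\zeta))-F(T'(\zeta))$. At $\zeta_0$, both $\|T\|_\alpha$ and $\|Y\|_\alpha$ are $\Theta(\Psi)$. Theorem~\ref{thm:trace} and H\"older's inequality give
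\begin{align*}
\Re\tr\big(X(\zeta_0)Y^*\big)&=\Re\tr\big(F(T)T^*\big)-\Re\tr\big(F(T)(T-Y)^*\big)-\Re\tr\big(F(T')Y^*\big)\\
&\ge\Omega(\Psi^\alpha)-O(\xi\Psi^\alpha)\ge1 .
\end{align*}

On the other hand, suppose that $Y_{uv}\neq0$. Then $(u,v)$ is owned by a level-$j$ segment without a bridge. The entry $X(\zeta)_{uv}$ is a finite linear combination of the entries $(T(\zeta)^q-T'(\zeta)^q)_{uv}$. It is therefore a polynomial in $\zeta$, and the monomial $\zeta^\ell$ occurs only if some $u$-$v$ walk of arcs has total length $\ell$ and contains an arc of level $j$. So this polynomial is divisible by $\zeta^{kg_j}$. By \eqref{eq:upper} and \eqref{eq:accretive}, it is bounded by $N^{O(1)}$ on the unit disk. The Schwarz lemma gives
\[
|X(\zeta_0)_{uv}|\le N^{O(1)}|\zeta_0|^{kg_j}\le N^{O(1)}e^{-k}.
\]
As $k\ge\log^2N$ and $|Y_{uv}|\le N$, we conclude that $|\tr(X(\zeta_0)Y^*)|<1$. This is a contradiction.
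\end{proof}

\section{Shortcut Sets and Exact Hopsets}\label{sec:exact}

Let $\hop_H(s,t)$ be the least number of hops on a shortest $s$-$t$ path in $G\cup H$. Theorems~\ref{thm:short} and~\ref{thm:exact} both follow from the next lemma.

\begin{lemma}\label{lem:main}
Suppose that either $G$ is a DAG with zero weights and $L=1$, or $G$ has positive integer weights and $L\in[n]$. For every $h\ge1$ we can compute, in expected polynomial time, a set $H$ of $O(n^\delta(n+Ln^2/h^{\alpha_\star}))$ edges such that $\hop_H(s,t)\le h$ whenever $d(s,t)\le L$.
\end{lemma}

\subsection{Algorithm Description}

We may assume $n^{\delta/4}\le h\le n$, since otherwise we can add all edges or none. Choose $\alpha\ge\alpha_\star-\delta/2$ and $J\ge82/\delta$. Let $k$ be the largest even integer with $2k^J\le h$. Then $D=k^J=\Theta(h)$ and $n^{\Omega(1)}\le k\le n^{1/J}$. We set
\[
p=\max\big(2n,\ 4k^{32}Ln^2/D^\alpha\big),\qquad c_0=2^{-J-1},\qquad\eta=c_0/(4k^2).
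\]
If $p>n^2$, we add all edges. Otherwise, the hypotheses of Lemma~\ref{lem:bridge} hold with $2n$ in place of $n$.

\paragraph{From paths to bundles.} Call a position \emph{even} if all its digits in base $k$ are even. There are $D/2^J$ even positions. A level-$i$ pair of even positions has length at least $g_{i-1}$, because the highest digit in which they differ changes by at least $2$.

We associate a bundle with each shortest path $v_0,\dots,v_{D-1}$ of weight at most $L$. In the DAG case, the ground set is $V$ in topological order, padded to size $2n$. The bundle consists of the single line $(v_a)_{a\text{ even}}$. In the weighted case, the ground set is $V\times\{0,\dots,2L-1\}$, ordered by the second coordinate with ties broken arbitrarily. The bundle consists of the $L$ lines
\[
\big((v_a,\ o+d(v_0,v_a))\big)_{a\text{ even}},\qquad o=0,\dots,L-1 .
\]
These are increasing and pairwise disjoint.

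\paragraph{Phases and rounds.} We start with $H=\emptyset$ and run $\Theta(\eta^{-1}\log n)$ \emph{phases}. At the start of a phase, we form a set $\Pi$ of paths in $G\cup H$. It contains one shortest path with $D-1$ hops for each pair with $d(s,t)\le L$ and $\hop_H(s,t)=D-1$. A path leaves $\Pi$ once $\hop_H$ of its endpoints has dropped by at least $\eta D$. The phase runs \emph{rounds} until $\Pi$ is empty.

In a round, $\mathcal P$ is the distribution of the bundle of a uniformly random path in $\Pi$. We draw a $p$-sample. For each path drawn at level $i$, we add its skip edges of stride $g_{i-4}$ to $H$. If less than an $\eta/2$ fraction of $\Pi$ leaves, we undo the round and try again.

\subsection{Correctness}

\begin{lemma}\label{lem:round}
The expected fraction of $\Pi$ that leaves in a round is at least $\eta$.
\end{lemma}
\begin{proof}
An arc of level $i\ge8$ has length $\ell\ge g_{i-1}$. After the round, its subpath can be traversed with the same weight and at most $2g_{i-4}+\ell/g_{i-4}\le3\ell/k^3$ hops.

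A bridge for a level-$j$ segment therefore yields a walk with at most $3kg_j/k^3\le g_{j-1}/2$ hops. This walk joins two vertices that are at least $g_{j-1}$ hops apart on the path of the segment. It has the same weight as the subpath between them: in the weighted case, both weights equal the difference of the second coordinates. So the bridge saves at least $g_j/(2k)$ hops.

Pick a random path of $\Pi$ and a random line of its bundle. The line has $2c_0D$ points. By Lemma~\ref{lem:bridge}, at least $c_0D$ of them lie in weak segments in expectation. The maximal weak segments occupy disjoint intervals of positions, so their savings add up. Each has a bridge with probability at least $1/k$. Hence the expected saving is at least $c_0D/(2k^2)=2\eta D$. As the saving is at most $D$, it is at least $\eta D$ with probability at least $\eta$.
\end{proof}

\subsection{Size and Runtime}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
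By Lemma~\ref{lem:round}, a round is kept with probability at least $\eta/2$. A phase keeps $O(\eta^{-1}\log n)$ rounds, so the expected time is polynomial. A round adds at most $\sum_im_iD/g_{i-4}=O(k^4p)$ edges. In total,
\[
|H|=O(k^9p)=O\big(k^{41}(n+Ln^2/h^\alpha)\big),
\]
which is within the claimed bound.

Suppose that $d(s,t)\le L$ and $\ell=\hop_H(s,t)\ge2D$ at the start of a phase. A shortest path with $\ell$ hops contains at least $\ell/(2D)$ disjoint subpaths with $D-1$ hops. The endpoints of each are represented in $\Pi$. So the phase reduces $\hop_H(s,t)$ to at most $(1-\eta/2)\ell$. After the last phase, $\hop_H(s,t)\le2D\le h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Join each vertex in both directions to a representative of its strongly connected component. Then apply Lemma~\ref{lem:main} to the DAG of components. This gives diameter $O(h)$ with $O(n^\delta(n+n^2/h^{\alpha_\star}))$ edges, which proves the trade-off for $h\le n^{1/\alpha_\star}$.

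In particular, $O(n^{1+\delta})$ edges give diameter $O(n^{1/\alpha_\star})$. Applying this to the graph $G'$ of Lemma~\ref{lem:sub} gives $O((n')^{1+\delta})$ edges and diameter $O(n\log n/(n')^{1/\sqrt2})$. The choice $n'=\min(n,(n\log n/h)^{\sqrt2})$ proves the trade-off for larger $h$, where we do not subsample if $n'=n$. The choice $n'=n^{1-\delta}$ proves the linear-size claim. Finally, we rescale $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We view an undirected edge as two directed ones. Apply Lemma~\ref{lem:sub} with $n'=\sqrt n$ and join all reachable pairs in $V'$. It remains to handle the two ends of each path, which have weight at most $L=W\ell=O(W\sqrt n\log n)$. Let $h=(nL)^{1/\alpha_\star}$. If $L>n$, the hopbound $2\ell+1$ is already $O(h)$. Otherwise, Lemma~\ref{lem:main} gives hopbound $2h+1$ with $O(n^{1+\delta})$ edges.

To obtain $O(n)$ edges, we apply this construction to the graph $G'$ of Lemma~\ref{lem:sub} with $n'=n^{1-\delta}$. Its weights are $O(Wn^\delta\log n)$, so the hopbound grows by a factor $n^{O(\delta)}$. We again rescale $\delta$.
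\end{proof}

\section{Approximate Hopsets}

By Theorem~\ref{thm:proj}, it will suffice to treat a weighted DAG. Throughout this section, $G$ is a DAG with integer weights in $[1,W]$, where $W\le\mathrm{poly}(n)$. We assume $1/\mathrm{polylog}(n)\le\epsilon\le1$.

\subsection{Algorithm Description}

Let $\gamma=(2\alpha-1)/(7\alpha-6)$, which tends to $\gamma_\star$ as $\alpha\to\alpha_\star$. We take $\alpha$ so close to $\alpha_\star$ that $\gamma<0.33$, and we take $J\ge800$. Let $k$ be the smallest even integer with $D=k^J\ge n^\gamma$. We set $Q=k^5D$ and $c_0=2^{-J-7}$, and let $\eta$ be a sufficiently small constant multiple of $k^{-7}$.

\paragraph{Penalties and phases.} For a penalty $\Delta$, the \emph{cost} of a path is its weight plus $\Delta$ times its number of hops. We start with $H=\emptyset$ and $\Delta=\epsilon/n$, and double $\Delta$ until it exceeds $nW$. For each penalty we run $\lceil k/\eta\rceil$ phases.

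At the start of a phase, we fix a \emph{canonical} cheapest path in $G\cup H$ for each reachable pair. We break ties consistently, so that subpaths of canonical paths are canonical. Let $\Pi$ consist of the canonical paths with $Q$ vertices and cost at most $\sqrt k\,Q\Delta$. A path leaves $\Pi$ once the minimum cost between its endpoints has dropped by at least $\eta Q\Delta$. As in Section~\ref{sec:exact}, we run rounds until $\Pi$ is empty, and we undo every round in which less than an $\eta/2$ fraction leaves.

\paragraph{A round.} We scale the weights so that $\Delta=1$. All paths below are drawn uniformly and independently from $\Pi$.
\begin{enumerate}
\item For $5\le i\le J+5$, draw $\lceil ng_i/Q\rceil$ paths and add their skip edges of stride $g_{i-3}$.
\item Draw $\lceil n/D^2\rceil$ paths and add their skip edges of stride $Q/k$.
\item Draw $D^2$ uniformly random vertices. For each such vertex $u$ and each path $\pi'$ from Step~2, define $\psi(z)=d(u,z)-w(\pi'[s',z])$ for $z\in\pi'$, where $s'$ is the first vertex of $\pi'$. For each multiple $\tau$ of $Q/k$ with $|\tau|\le kQ$, add an edge from $u$ to the first $z$ with $\psi(z)\le\tau$, if there is one.
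\end{enumerate}
Steps 2 and 3 follow the vertex-to-path connections of \cite{KP22,BW23}. A round adds $O(k^3n)$ edges.

\subsection{Correctness}

\begin{lemma}\label{lem:round2}
The expected fraction of $\Pi$ that leaves in a round is at least $\eta$.
\end{lemma}

\paragraph{Setup.} Let $\pi$ be uniform in $\Pi$. Let $q(v)$ and $q(u,v)$ be the probabilities that $\pi$ contains $v$, and both $u$ and $v$, respectively. A \emph{block} of level $i\le J+5$ is the subpath at an interval of positions $[tg_i,(t+1)g_i)$. We use three kinds of exceptions.
\begin{itemize}
\item A block of level $i\ge5$ is \emph{popular} if it has vertices $u,v$ at least $g_{i-2}$ hops apart with $q(u,v)\ge Q/(ng_i)$.
\item A block of level $i$ is \emph{expensive} if its cost exceeds $kg_i$.
\item A vertex $v$ is \emph{rare} if $q(v)<Q/(kn)$.
\end{itemize}

Consider a popular block of level $i$ with witnesses $u,v$. With probability at least $1/2$, a path drawn for level $i$ in Step~1 contains $u$ and $v$. Being canonical, it contains the same $u$-$v$ subpath. Its skip edges then at least halve the number of hops on this subpath, which saves at least $g_i/(2k^2)$.

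Suppose that popular blocks cover at least $c_0Q$ positions of $\pi$ in expectation. Summing over the maximal popular blocks, we save $\Omega(Q/k^2)$ hops in expectation, and never more than $Q$. So Lemma~\ref{lem:round2} holds in this case. From now on we assume the opposite.

Call a position of $\pi$ \emph{regular} if it is even, its vertex is not rare, and it lies in no popular or expensive block. There are $4c_0Q$ even positions. Rare vertices occupy at most $Q/k$ positions in expectation. The expensive blocks of each level cover at most $Q/\sqrt k$ positions. Hence $\pi$ has at least $2c_0Q$ regular positions in expectation.

For the analysis only, we apply Lemma~\ref{lem:bridge} with $L=1$ and $p=k^{16}D^6/n$. The ground set is $V$ in topological order. The random line consists of the regular positions in a uniformly random level-$J$ block of $\pi$. We have $1\le p\le k^{16}n^{0.98}\le n$. Further, $D\ge n^\gamma$ gives $p^{\alpha-1}\ge k^{32}(n/D)^\alpha$, which is \eqref{eq:hyp}.

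Let $X$ be the set of vertices at regular positions of $\pi$ that lie in weak segments. Lemma~\ref{lem:bridge} gives $\E|X|\ge c_0Q$. So $|X|\ge c_0Q/2$ with probability at least $c_0/2$, and we fix a path $\pi$ with this property. Let $X_1$ and $X_2$ be the first and the last $\lfloor|X|/3\rfloor$ vertices of $X$.

\paragraph{Tubes.} The \emph{tube} $I_\sigma$ of a level-$j$ segment $\sigma$ is the set of all vertices on paths of cost at most $k^3g_j$ between two points of $\sigma$.

\begin{lemma}\label{lem:tube}
Every weak segment $\sigma$ of level $j$ has $|I_\sigma|\ge g_jn/(3k^{12}D^3)$.
\end{lemma}
\begin{proof}
An arc of level $i$ has length at least $g_{i-1}$ and lies in a level-$i$ block that is not expensive. Its subpath therefore costs at most $k^2$ times its length. So a bridge for $\sigma$ expands to a path of cost at most $k^3g_j$, which lies in $I_\sigma$.

Call a pair $u,v\in I_\sigma$ \emph{light} if $q(u,v)<Q/(ng_j)$. A level-$j$ arc of the bridge expands to at least $g_{j-1}$ hops within a level-$j$ block that is not popular. Hence it contains at least $(g_{j-1}-g_{j-2})^2/2\ge g_j^2/(4k^2)$ light pairs. On the other hand, the expected number of light pairs on the $m_j$ paths drawn for level $j$ of the $p$-sample is at most $m_j|I_\sigma|^2Q/(ng_j)\le2k^5|I_\sigma|^2p/n$. Since $\sigma$ is weak, Markov's inequality gives
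\[
\frac1k\le\frac{8k^7|I_\sigma|^2p}{ng_j^2}=\frac{8k^{23}|I_\sigma|^2D^6}{n^2g_j^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hit}
A uniformly random $\pi'\in\Pi$ meets $X_2$ with probability $\Omega(D^2/n)$.
\end{lemma}
\begin{proof}
Let $Z=\sum_{v\in X_2\cap\pi'}1/q(v)$. Then $\E Z=|X_2|$ and $\E Z^2=\sum_{u,v\in X_2}q(u,v)/(q(u)q(v))$. Fix $u$. At most $k^4$ vertices $v$ lie in its block of level $4$, and each contributes at most $1/q(u)\le kn/Q$. For $i\ge5$, there are at most $g_i$ vertices $v$ whose least common block with $u$ has level $i$. They are at least $g_{i-1}$ hops from $u$, and that block is not popular. So each contributes at most $\frac Q{ng_i}(kn/Q)^2$. Altogether $\E Z^2=O(|X_2|k^5n/Q)$, and
\[
\Pr[Z>0]\ge\frac{(\E Z)^2}{\E Z^2}=\Omega\Big(\frac{Q^2}{k^5n}\Big)=\Omega(D^2/n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round2}]
In the topological order, a tube lies between the first and the last point of its segment. So the maximal weak segments that meet $X_1$ have disjoint tubes. By Lemma~\ref{lem:tube}, these tubes contain $\Omega(Qn/(k^{12}D^3))=\Omega(n/(k^7D^2))$ vertices in total. Thus, with probability $\Omega(k^{-7})$, Step~3 draws a vertex $u$ in such a tube $I_\sigma$. Independently and with constant probability, Step~2 draws a path $\pi'$ through some $x\in X_2$, by Lemma~\ref{lem:hit}. We show that $\pi$ leaves $\Pi$ if both events occur.

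The vertex $u$ lies on a path of cost at most $k^3D\le Q/k$ from some $y\in\sigma$ to some $y'\in\sigma$. On $\pi$, the vertex $x$ comes at least $|X|/3-D=\Omega(Q)$ hops after $y'$. In particular, $d(u,x)\le Q/k+w(\pi[y,x])$, and so $|\psi(x)|\le2\sqrt k\,Q$.

Let $\tau$ be the least multiple of $Q/k$ with $\tau\ge\psi(x)$. The edge $(u,z)$ added for $\tau$ enters $\pi'$ no later than at $x$, and
\[
d(u,z)+w(\pi'[z,x])=\psi(z)-\psi(x)+d(u,x)\le w(\pi[y,x])+2Q/k .
\]
With the skip edges of $\pi'$, this route from $u$ to $x$ needs $O(Q/k)$ hops. So we can travel from $y$ through $u$ to $x$ at cost $w(\pi[y,x])+O(Q/k)$. The subpath $\pi[y,x]$ costs $w(\pi[y,x])+\Omega(Q)$. We save $\Omega(Q)\ge\eta Q$, as required.
\end{proof}

\subsection{Hopbound and Size}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
We first finish the analysis for DAGs. By Lemma~\ref{lem:round2}, the expected time is polynomial. We keep $O(k\eta^{-2}\log^2n)$ rounds, so $|H|=O(k^{19}n)$.

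Fix $s\ne t$ with $d=d(s,t)<\infty$. Suppose that at the start of a phase the canonical $s$-$t$ path has cost $C$ and $\ell$ hops, where $\ell\ge2Q$ and $\ell\Delta\ge4C/\sqrt k$. It contains at least $\ell/(2Q)$ disjoint subpaths with $Q$ vertices. At most $C/(\sqrt k\,Q\Delta)\le\ell/(4Q)$ of them are too costly to belong to $\Pi$. So the phase reduces $C$ by at least $\eta\ell\Delta/4\ge\eta C/\sqrt k$. Since $1\le C\le\mathrm{poly}(n)$, this cannot happen in all $\lceil k/\eta\rceil$ phases of one penalty.

Let $C_\Delta$ be the minimum $s$-$t$ cost when we start to use the penalty $\Delta$. We have shown that at some time there is a path of cost at most $C_\Delta$ with $\ell\Delta\le2Q\Delta+4C_\Delta/\sqrt k$. Doubling the penalty raises its cost by $\ell\Delta$. Therefore
\[
C_{2\Delta}\le(1+4/\sqrt k)\,C_\Delta+2Q\Delta .
\]
Initially $C_{\epsilon/n}\le(1+\epsilon)d$. There are $O(\log n)$ doublings and $k=n^{\Omega(1)}$. So for large $n$, every penalty satisfies $C_\Delta\le(1+\epsilon)\big((1+\epsilon)d+2Q\Delta\big)$. For the penalty in $[\epsilon d/Q,2\epsilon d/Q)$, this gives a path of cost at most $(1+11\epsilon)d$. Its weight is at least $d$, so it has at most $11Q$ hops.

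We take $\alpha$ close to $\alpha_\star$ and $J$ large, and rescale $\epsilon$. Then every DAG has a $(1+\epsilon)$-approximate hopset with $O(n^{1+\delta})$ edges and hopbound $O(n^{\gamma_\star+\delta})$.

For a general digraph, we apply this to the DAG of Theorem~\ref{thm:proj} and map each added edge back to $G$. This increases neither the weight nor the number of hops of any path. We run the whole construction on the graph $G'$ of Lemma~\ref{lem:sub} with $n'=n^{1-\delta}$, which reduces the size to $O(n)$. Rescaling $\delta$ and $\epsilon$ completes the proof.
\end{proof}

\begin{thebibliography}{CLMW26}
\small

\bibitem[BDH+26]{BDH+26} B. Bals, D. Dadush, G. Hoppenworth, Y. Nazari and R. Rao K.N. Faster directed hopsets, distance preservers, and deterministic shortcut sets. arXiv:2610.12057, 2026.

\bibitem[BFH+26]{BFH+26} A. Bernstein, H. Fleischmann, B. Haeupler, G. Hoppenworth and T. Saranurak. Polynomial lower bounds for Steiner shortcuts via test functions. arXiv:2611.07043, 2026.

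\bibitem[BH23]{BH23} G. Bodwin and G. Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. FOCS 2023.

\bibitem[BHT23]{BHT23} G. Bodwin, G. Hoppenworth and O. Trabelsi. Bridge girth: A unifying notion in network design. FOCS 2023.

\bibitem[BW23]{BW23} A. Bernstein and N. Wein. Closing the gap between directed hopsets and shortcut sets. SODA 2023.

\bibitem[CLMW26]{CLMW26} B. Cui, H. Li, X. Miao and H. Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.

\bibitem[GK70]{GK70} I. Gohberg and M. Krein. \emph{Theory and Applications of Volterra Operators in Hilbert Space}. American Mathematical Society, 1970.

\bibitem[Hei23]{Hei23} O. Hein\"avaara. Tracial joint spectral measures. arXiv:2310.03227, 2023.

\bibitem[Hes03]{Hes03} W. Hesse. Directed graphs requiring large numbers of shortcuts. SODA 2003.

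\bibitem[HJS26]{HJS26} B. Haeupler, Y. Jiang and T. Saranurak. DAG projections: Reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.

\bibitem[HRZ26]{HRZ26} B. Haeupler, A. Roeyskoe and Z. Zhang. Better diameter bounds for efficient shortcuts and a structural criterion for constructiveness. arXiv:2602.10747, 2026.

\bibitem[HXX25]{HXX25} G. Hoppenworth, Y. Xu and Z. Xu. New separations and reductions for directed hopsets and preservers. SODA 2025.

\bibitem[KMP22]{KMP22} R. Kyng, S. Meierhans and M. Probst Gutenberg. Incremental SSSP for sparse digraphs beyond the hopset barrier. SODA 2022.

\bibitem[KP22]{KP22} S. Kogan and M. Parter. New diameter-reducing shortcuts and directed hopsets: Breaking the $\sqrt n$ barrier. SODA 2022.

\bibitem[Liu25]{Liu25} Y. P. Liu. Incremental shortest paths in almost linear time via a modified interior point method. arXiv:2506.19207, 2025.

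\bibitem[Lon26]{Lon26} Z. Long. Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections. arXiv:2610.10158, 2026.

\bibitem[Pic72]{Pic72} S. K. Pichorides. On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov. \emph{Studia Mathematica} 44, 1972.

\bibitem[Tho92]{Tho92} M. Thorup. On shortcutting digraphs. WG 1992.

\bibitem[Tro12]{Tro12} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics} 12, 2012.

\bibitem[UY91]{UY91} J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM Journal on Computing} 20, 1991.

\bibitem[VXX24]{VXX24} V. Vassilevska Williams, Y. Xu and Z. Xu. Simpler and higher lower bounds for shortcut sets. SODA 2024.

\end{thebibliography}

\end{document}
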